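\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{setup}[theorem]{Setup}

\newcommand{\Sc}{\operatorname{Scal}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\CPbar}{\overline{\mathbb{CP}}{}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\sqrt{-1}\,}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}
\newcommand{\cL}{\mathcal L}

\title[Failure of scalar curvature extremality for non-spin maps]
{Failure of scalar curvature extremality for non-spin maps to the complex projective plane}
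\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $g$ be a K\"ahler metric of positive Ricci curvature on $\CP^2$. A closed four-manifold with an area-nonincreasing spin map of nonzero degree to $(\CP^2,g)$ cannot have larger scalar curvature everywhere. We prove that, for suitable $g$, this is false without the spin condition, even for maps which strictly decrease lengths. Thus Gromov's conjecture on the fibers of maps to area-extremal manifolds fails for a target of positive Ricci curvature. The proof concentrates the Ricci curvature near a cubic curve and replaces the nearly Ricci-flat complement of the curve by a non-spin manifold of positive scalar curvature.
\end{abstract}

\maketitle

\section{Introduction}

In \emph{A dozen problems, questions and conjectures about positive scalar curvature}, Gromov considers maps $f:X\to Y$ between closed manifolds of positive scalar curvature which satisfy
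\begin{equation}\label{eq:decreasing}
 \Sc_X>\|df\|^2\,\Sc_Y\circ f.
\end{equation}
He calls them strictly length decreasing$/\mathrm{Sc}$. His Conjecture~$C_4$ predicts that such a map to an area-extremal manifold is homotopic to a map with a regular fiber which admits positive scalar curvature \cite[\S4]{GromovDozen}. If $X$ and $Y$ have the same dimension, this says that $f$ has degree zero. The Dirac operator gives that conclusion for many targets, provided that $f$ is a \emph{spin map}, that is, $w_2(X)=f^*w_2(Y)$. Whether the spin condition is needed is a recurring question in \cite{GromovDozen,GromovFourLectures}. We show here that it is needed.

A metric $g$ on $Y$ is \emph{area-extremal} if every metric $g'$ with $g'\geq g$ on $\Lambda^2TY$ and $\Sc_{g'}\geq\Sc_g$ satisfies $\Sc_{g'}=\Sc_g$. Goette--Semmelmann proved that every closed K\"ahler manifold of positive Ricci curvature has this property \cite{GSKahler}.

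\begin{theorem}\label{thm:main}
There are a K\"ahler metric $g$ of positive Ricci curvature on $\CP^2$, a closed Riemannian four-manifold $X$, and a smooth map $f:X\to\CP^2$ of degree one such that
\[
 \|df\|<1,\qquad \Sc_X>\Sc_g\circ f
\]
at every point of $X$. The manifold $X$ is a connected sum of copies of $\CP^2$ and $\CPbar^2$.
\end{theorem}

No spin map of nonzero degree has these properties, even if lengths are replaced by areas; see Proposition~\ref{prop:spin}. Products with tori give counterexamples to the conjecture with fibers of every dimension.

\begin{corollary}\label{cor:fibers}
Let $g$ be the area-extremal metric of Theorem~\ref{thm:main}. For every $m\geq0$, there is a map from a closed $(m+4)$-manifold to $(\CP^2,g)$ which satisfies \eqref{eq:decreasing} and for which every regular fiber of every homotopic smooth map is nonempty and admits no metric of positive scalar curvature.
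\end{corollary}

Sharp comparison theorems for scalar curvature begin with Llarull's theorem for the sphere \cite{Llarull}. Extensions to other targets are due to Min-Oo \cite{MinOo} and Goette--Semmelmann \cite{GSKahler,GSSymmetric}, and the scale-invariant form \eqref{eq:decreasing} goes back to Listing \cite{Listing}. Spin maps to arbitrary compact symmetric spaces are treated in \cite{Symmetric}. For length-nonincreasing maps to the round sphere, the spin condition was removed by Cecchini--Wang--Xie--Zhu in dimension four \cite{CWXZ} and by Wang--Wang--Xie--Zhu in all dimensions \cite{WWXZ}. Theorem~\ref{thm:main} shows that these last results do not extend to the K\"ahler targets of \cite{GSKahler}. Our metric $g$ is far from the Fubini--Study metric, and we do not decide Conjecture~$C_4$ for spheres or other symmetric targets.

If Ricci-flat factors are allowed, there is an obvious example. The manifold $K3\#\CP^2$ admits positive scalar curvature, so one can take $Y=K3\times S^2$ and $X=(K3\#\CP^2)\times S^2$. Two difficulties arise when the Ricci curvature is required to be positive. First, a Ricci-flat piece can now appear only as a limit of open subsets of $Y$. Enlarging such a piece destroys the scalar curvature inequality on the rest of $Y$, unless the enlargement can be undone in the directions which carry the curvature. Second, the replacement for that piece must map to it, and therefore cannot have a smaller fundamental group.

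We use the complement of a smooth cubic $D\subset\CP^2$, with the Ricci-flat metric of Tian--Yau \cite{TianYau}. Its end is a family of circle bundles over $D$. We close this end far out, by a metric of the type introduced by Calabi \cite{Calabi}, so that the Ricci curvature becomes positive everywhere. Near $D$, the Ricci form is essentially the usual regularization of the current of integration over $D$, as in \cite{CDS}. A related degeneration of K\"ahler--Einstein cone metrics was constructed by Biquard--Guenancia \cite{BiquardGuenancia}.

We then fill the circle bundle by a manifold of positive scalar curvature in which a circle of the \emph{base} $D$ shrinks to a point. The idea of gaining curvature from a filling over which a spin structure does not extend is known from counterexamples to positive mass statements \cite{Witten,LeBrun,BrillPfister}. The fiber circle must survive, since it generates $\pi_1(\CP^2\setminus D)=\Z/3$, and we arrange this with the help of the orbifold $\CP^2/(\Z/3)$. After scaling up the filling, we spend its positive scalar curvature along the end to bring the two directions normal to $D$ back to their original size. The directions tangent to $D$ stay large.

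Section~\ref{sec:kahler} constructs the K\"ahler metrics, and Section~\ref{sec:filling} constructs the filling. Theorem~\ref{thm:main} and Corollary~\ref{cor:fibers} are proved in Section~\ref{sec:proof}. Two elementary curvature computations are placed in Appendix~\ref{app:curvature}, and the estimate for spin maps is recalled in Appendix~\ref{app:spin}.

\textit{Disclosure of AI use.}
This paper was written by Claude, an AI system. It has not been checked by a human referee.

\section{K\"ahler metrics with Ricci curvature concentrated near a cubic}\label{sec:kahler}

The purpose of this section is to approximate the Tian--Yau metric by K\"ahler metrics of positive Ricci curvature on $\CP^2$, with explicit control near the cubic.

A K\"ahler form $\omega=\ii g_{j\bar k}\,dz^j\wedge d\bar z^k$ has Riemannian metric $\omega(\cdot,J\cdot)$, and our conventions are
\[
 \Ric(\omega)=-\ddb\log\det(g_{j\bar k}),\qquad
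 \Sc=2\tr_\omega\Ric(\omega).
\]
Throughout the paper, $\chi:\mathbb R\to[0,1]$ is a fixed smooth function which equals $1$ on $(-\infty,-1]$ and $0$ on $[0,\infty)$.

\subsection{Setup and statement}

\begin{setup}\label{setup:TY}
Let $Y=\CP^2$, let $D\subset Y$ be a smooth cubic biholomorphic to the square torus, and put $Y^\circ=Y\setminus D$. Let $S$ be a section of $L=\mathcal O(3)$ which defines $D$. We fix a Hermitian metric on $L$ for which the function $t=-\log|S|^2$ has the following properties.
\begin{enumerate}[label=\textup{(T\arabic*)},leftmargin=3.4em]
\item\label{T:flat}
The curvature form $\omega_0$, which equals $\ddb t$ on $Y^\circ$, restricts on $D$ to the K\"ahler form $\omega_D$ of a flat metric $g_D$.
\item\label{T:decay}
There is a Ricci-flat K\"ahler metric $g_\infty$ on $Y^\circ$ whose K\"ahler form is
\[
 \omega_\infty=\ddb\bigl(\tfrac23t^{3/2}+u\bigr)
\]
for large $t$. Here $|\nabla^ju|=O(e^{-\delta\sqrt t})$ for some $\delta>0$ and every $j\geq0$, with respect to the metric $\ddb(\frac23t^{3/2})$.
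\end{enumerate}
The existence of $g_\infty$ is due to Tian--Yau \cite{TianYau}, and the decay estimate is due to Hein \cite{Hein}. Both are stated in this form in \cite[\S3]{HSVZ}.
\end{setup}

Write $Y_a=\{t\leq a\}$ and $U_a=\{t\geq a\}\cup D$. Choose a smooth retraction $\pi$ of a neighborhood of $D$ onto $D$, and a unitary isomorphism $L\cong\pi^*(L|_D)$ which is the identity over $D$. For large $a$, the map
\[
 \Phi(p)=S(p)\in L_{\pi(p)}
\]
identifies $U_a$ with a disk bundle in $L|_D$. It thus identifies $U_a\setminus D$ with $[a,\infty)\times N$, where $N\to D$ is the unit circle bundle of $L|_D$, a line bundle of degree $9$. Let $\theta$ be the connection form on $N$ of the Chern connection. It has integral $2\pi$ over each fiber, and $d\theta=-\omega_D$. For positive functions $A,B$ of $t$, put
\begin{equation}\label{eq:ansatz}
 g[A,B]=A\bigl(\tfrac14dt^2+\theta^2\bigr)+B\,g_D.
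\end{equation}

For a large parameter $T$, define
\[
 \varepsilon=e^{-T},\qquad
 w=-\log(|S|^2+\varepsilon),\qquad
 q=\frac{|S|^2}{|S|^2+\varepsilon}.
\]
The functions $w$ and $q$ are smooth on $Y$. As functions of $t$, they satisfy
\begin{equation}\label{eq:wq}
 \frac{dw}{dt}=q,\qquad \frac{dq}{dt}=-q(1-q),\qquad
 0\leq\min\{t,T\}-w\leq\log2.
\end{equation}
On $Y^\circ$ we also allow $T=\infty$, in which case $w=t$ and $q=1$.

\begin{theorem}\label{thm:kahler}
There are constants $a,C>0$ such that, for every sufficiently large finite $T$, there is a K\"ahler metric $g_T$ on $Y$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.8em]
\item\label{K:Ricci} The Ricci curvature of $g_T$ is positive.
\item\label{K:limit} As $T\to\infty$, $g_T\to g_\infty$ smoothly on compact subsets of $Y^\circ$.
\item\label{K:end} On $U_a$,
\[
 \begin{gathered}
 g_T\leq(1+Cw^{-3})\,g[qw^{-1/2},w^{1/2}],\\
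 \Sc_{g_T}\leq4(1-q)\sqrt w\,\Bigl(1+\frac1{2w}+Cw^{-3}\Bigr).
 \end{gathered}
\]
\end{enumerate}
\end{theorem}

The proof has three steps. We compute the Ricci form of an explicit model on $L|_D$. We next transplant the model to $Y$ and compare the Ricci forms. The Ricci form of the model has size $1-q$, which is extremely small when $t\ll T$, so the error must be estimated relative to $1-q$. Finally, we solve a linear equation to make the Ricci form positive on the remaining compact set.

\subsection{The model near the cubic}

Cover $D$ by finitely many relatively compact holomorphic charts $(x,s)$ of $Y$, where $s$ is the coefficient of $S$ in a holomorphic frame and $\omega_D=\ii dx\wedge d\bar x$. In each chart,
\[
 t=-\log|s|^2+k(x,s)
\]
with $k$ smooth. The pair $(x,s)$ also serves as a holomorphic chart of $L|_D$, on which the corresponding function is
\[
 \hat t=-\log|s|^2+k(x,0).
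\]
A hat will indicate that an expression is formed with $\hat t$ in place of $t$. In particular, $\hat\omega_0=\omega_D$.

We make estimates at a point $p$ near $D$ in the coordinates
\[
 (x,y),\qquad y=s/\rho,\qquad \rho=e^{-w(p)/2},
\]
where $\rho$ is regarded as a constant. We say that a tensor \emph{has jets $O(\varphi)$} if its coefficients in these coordinates and their derivatives of any fixed order are bounded at $p$ by a multiple of $\varphi(p)$, uniformly in $p$ and $T$. It is \emph{negligible} if it has jets $O(w^{-n})$ for every $n$. Where $t\leq T$, the values of $\rho$ for $T$ and for $\infty$ differ by a factor of at most $\sqrt2$, so either can be used.

Let $F_T(t)$ be a primitive of $\sqrt w$, and define
\[
 \begin{aligned}
 \eta_T&=\ddb F_T(t)
 =\sqrt w\,\omega_0+\frac{q}{2\sqrt w}\,\ii\partial t\wedge\bar\partial t,\\
 \varpi&=\omega_D+\hat q\,\ii\partial\hat t\wedge\bar\partial\hat t.
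 \end{aligned}
\]
Thus $\omega_\infty=\eta_\infty+\ddb u$ for large $t$.

\begin{lemma}\label{lem:model}
The following hold where $w$ is sufficiently large.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.8em]
\item\label{M:bounds}
For finite $T$, the forms $\eta_T$, $\hat\eta_T$, and $\varpi$ are smooth across $D$. The form $\varpi$ is uniformly equivalent at $p$ to the Euclidean form in $(x,y)$. The form $\hat\eta_T$ has jets $O(\sqrt w)$ and satisfies $\hat\eta_T\geq\varpi/(3\sqrt w)$.
\item\label{M:errors}
The form $\eta_T-\hat\eta_T$ is negligible. Where $t\leq T$, the form $dt$ has jets $O(1)$ and $u$ is negligible.
\item\label{M:Ricci}
On $L|_D$, the Riemannian metric of $\hat\eta_T$ is $g[qw^{-1/2},w^{1/2}]$, and
\begin{equation}\label{eq:model-Ricci}
 \Ric(\hat\eta_T)=(1-\hat q)\,\varpi,\qquad
 \tr_{\hat\eta_T}\varpi=2\sqrt{\hat w}+\frac1{\sqrt{\hat w}}.
\end{equation}
\end{enumerate}
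\end{lemma}

\begin{proof}
Put $Q=|y|^2e^{-k}+\rho^{-2}\varepsilon$. Then $Q(p)=1$, so $y(p)$ is bounded and $Q$ has jets $O(1)$. We have $w=-2\log\rho-\log Q$ and
\[
 q\,\ii\partial t\wedge\bar\partial t
 =\frac{e^{-k}}Q\,\ii(dy-y\,\partial k)\wedge\overline{(dy-y\,\partial k)}.
\]
Moreover, $k(x,\rho y)-k(x,0)$ has jets $O(\rho)$. These formulas prove \ref{M:bounds} and the first assertion of \ref{M:errors}. If $t(p)\leq T$, then $|y(p)|$ is bounded below, so $dt$ has jets $O(1)$. The Christoffel symbols of $\eta_\infty$ and their derivatives are bounded by powers of $t$. Hence \ref{T:decay} shows that $u$ is negligible there.

Since $\partial\hat t=\frac12d\hat t-\ii\theta$, the form $\ii\partial\hat t\wedge\bar\partial\hat t$ corresponds to the symmetric tensor $2(\frac14d\hat t^{\,2}+\theta^2)$. This identifies the Riemannian metric. The determinant of $\hat\eta_T$ in the coordinates $(x,s)$ is $\hat q/(2|s|^2)$. Thus $\Ric(\hat\eta_T)=-\ddb\log\hat q$ away from $D$, and \eqref{eq:model-Ricci} follows from \eqref{eq:wq}.
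\end{proof}

\subsection{The Ricci form near the cubic}

Near $D$, define
\[
 \omega_T'=\eta_T+\ddb\bigl(\chi(t-T)\,u\bigr).
\]

\begin{lemma}\label{lem:relative}
There is $t_0$ such that, for all finite $T\geq t_0+1$, the form $\omega_T'$ is K\"ahler on $U_{t_0}$, the difference $\omega_T'-\hat\eta_T$ is negligible, and
\begin{equation}\label{eq:relative}
 \Ric(\omega_T')=(1-q)\bigl(\varpi+O(w^{-n})\bigr)
 \geq\tfrac12(1-q)\,\varpi
\end{equation}
for every $n$, with constants independent of $T$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:model} shows that $\omega_T'-\hat\eta_T$ is negligible, and hence that $\omega_T'>0$ if $t_0$ is large.

The Ricci form is a rational function $R$ of the $2$-jet of the coefficient matrix, and its denominator is a power of the determinant. All the K\"ahler forms in this proof have their $2$-jets in the convex set on which the entries are at most $C\sqrt w$ and the least eigenvalue of the matrix is at least $c/\sqrt w$. On this set, the first two derivatives of $R$ are bounded by a power of $w$. We also note that $1-q=\varepsilon e^w$, so $1-\hat q=(1-q)(1+O(\rho))$.

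If $t\geq T-1$, then $1-q\geq(1+e)^{-1}$. In this region, the equality in \eqref{eq:relative} follows from \eqref{eq:model-Ricci} and the bound for the first derivative of $R$.

Suppose that $t\leq T-1$, and put $E=\varepsilon e^t$. Then $E\leq1$ and $1-q=E/(1+E)$. We have
\[
 \omega_T'=\omega_\infty+\beta,\qquad
 \hat\eta_T=\hat\eta_\infty+\hat\beta,\qquad
 \beta=b\,\omega_0+\frac{db}{dt}\,\ii\partial t\wedge\bar\partial t,
\]
where
\begin{equation}\label{eq:b}
 b=\sqrt w-\sqrt t=-\frac{\log(1+E)}{\sqrt w+\sqrt t}.
\end{equation}
The function $b$ and all its derivatives in $t$ are $O(E)$. Therefore $\beta$ has jets $O(E)$, and $\beta-\hat\beta$ has jets $O(\rho E)$. Both $\omega_\infty$ and $\hat\eta_\infty$ are Ricci-flat, so
\[
 \Ric(\omega_T')-\Ric(\hat\eta_T)
 =\int_0^1\Bigl(dR_{\omega_\infty+\tau\beta}(\beta)
 -dR_{\hat\eta_\infty+\tau\hat\beta}(\hat\beta)\Bigr)\,d\tau.
\]
Since $\omega_\infty-\hat\eta_\infty$ is negligible, the integrand is $O(Ew^{-n})$ for every $n$. This proves the equality in \eqref{eq:relative}. The inequality follows after increasing $t_0$.
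\end{proof}

\subsection{The correction on a compact set}

Let $\Box\varphi=\tr_{\omega_\infty}\ddb\varphi$. The linearization of $\varphi\mapsto\Ric(\omega_\infty+\ddb\varphi)$ at zero is
\[
 \cL\varphi=-\ddb(\Box\varphi).
\]
With $b$ as in \eqref{eq:b}, define functions on $Y^\circ$, supported in $\{t\geq t_0\}$, by
\[
 \psi_T=\chi(t_0-t)\int_{t_0}^tb(\tau)\,d\tau,\qquad
 \psi=-\chi(t_0-t)\int_{t_0}^t\frac{e^\tau}{2\sqrt\tau}\,d\tau.
\]
Then $\varepsilon^{-1}\psi_T\to\psi$ smoothly on compact sets, and
\begin{equation}\label{eq:overlap}
 \omega_T'=\omega_\infty+\ddb\psi_T
 \qquad\text{on }\{t_0+1\leq t\leq T-1\}.
\end{equation}

\begin{lemma}\label{lem:correction}
There is $v\in C_c^\infty(Y^\circ)$ such that $\cL(\psi+v)>0$ on $Y^\circ$.
\end{lemma}

\begin{proof}
Divide \eqref{eq:relative} by $\varepsilon$ and let $T\to\infty$. By \eqref{eq:overlap}, this gives
\begin{equation}\label{eq:Lpsi}
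 \cL\psi\geq\tfrac12e^t\,\varpi\qquad\text{for }t\geq t_0+1,
\end{equation}
where $\varpi$ is now formed with $T=\infty$. Thus $\varphi_1=-\Box\psi$ is strictly plurisubharmonic on this set. The identity $t^{-1/2}\psi'+2t^{1/2}\psi''=-e^t$ and Lemma~\ref{lem:model} show that $e^{-t}\varphi_1\to1$ as $t\to\infty$.

Let $t_{\mathrm{FS}}=-\log|S|_{\mathrm{FS}}^2$ be defined using the Fubini--Study metric on $L$. It is strictly plurisubharmonic on $Y^\circ$ and differs from $t$ by a bounded function. Choose $C_0$ with $t_{\mathrm{FS}}+C_0>\varphi_1+1$ on $Y_{t_0+2}$, and let $\varphi_2$ be a regularized maximum of $\varphi_1$ and $t_{\mathrm{FS}}+C_0$. Then $\varphi_2$ is strictly plurisubharmonic on $Y^\circ$, and $\varphi_1-\varphi_2$ has compact support.

For large $a$, solve the Dirichlet problem
\[
 \Box v_a=\varphi_1-\varphi_2\quad\text{on }Y_a,\qquad
 v_a=0\quad\text{on }\partial Y_a.
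\]
There is $C_1$, independent of $a$, with $|\varphi_1-\varphi_2|\leq C_1\Box t_{\mathrm{FS}}$. The maximum principle for $C_1t_{\mathrm{FS}}\pm v_a$ gives $|v_a|\leq Ca$.

We need derivative bounds at a point $p$ with $a-2\leq t(p)\leq a-1$. On a ball of fixed radius about $p$ in the coordinates $(x,y)$, we have $\Box v_a=0$, the coefficients of $\omega_\infty$ and their derivatives are $O(\sqrt a)$, and the least eigenvalue is at least $c/\sqrt a$. Choose complex affine coordinates centered at $p$ in which $a^4\omega_\infty$ is Euclidean at $p$. Their unit ball has radius $O(a^{-7/4})$ in $(x,y)$. On this ball, $a^4\omega_\infty$ therefore converges smoothly to the Euclidean form as $a\to\infty$. Interior elliptic estimates now bound the derivatives of $v_a$ at $p$ of order at most four, in the coordinates $(x,y)$, by a fixed power of $a$.

Set $v=\chi(t-a+1)v_a$, extended by zero. On $Y_{a-2}$,
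\[
 \cL(\psi+v)=\ddb\varphi_2>0.
\]
On $\{t\geq a-2\}$, the form $\cL v$ is bounded with respect to $\varpi$ by a fixed power of $a$, whereas $\cL\psi\geq\frac12e^{a-2}\varpi$ by \eqref{eq:Lpsi}. The lemma follows by taking $a$ large.
\end{proof}

\subsection{Proof of the approximation theorem}

\begin{proof}[Proof of Theorem~\ref{thm:kahler}]
Fix $v$ from Lemma~\ref{lem:correction} and $a\geq t_0+2$ such that $v$ is supported in $Y_{a-1}$. For $T\geq a+2$, define
\[
 \omega_T=
 \begin{cases}
  \omega_\infty+\ddb(\psi_T+\varepsilon v)&\text{on }Y_a,\\
  \omega_T'&\text{on }U_a.
 \end{cases}
\]
The two expressions agree near $\partial Y_a$ by \eqref{eq:overlap}. The forms $\omega_T$ converge to $\omega_\infty$ smoothly on compact subsets of $Y^\circ$. With Lemma~\ref{lem:relative}, this shows that they are K\"ahler for large $T$ and proves \ref{K:limit}. On the compact set $Y_a$,
\[
 \varepsilon^{-1}\Ric(\omega_T)\longrightarrow\cL(\psi+v)>0.
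\]
Together with \eqref{eq:relative}, this proves \ref{K:Ricci}.

Taking the trace of \eqref{eq:relative} and using \eqref{eq:model-Ricci} gives the scalar curvature bound in \ref{K:end}. For the metric bound, it remains to compare the identification $\Phi$ with the one given by a chart. In the coordinates $(x,s)$,
\[
 \Phi(x,s)=\bigl(x+\xi(x,s),\,s(1+\zeta(x,s))\bigr),
\]
where $\xi$ and $\zeta$ are smooth and vanish for $s=0$. Hence, in the coordinates $(x,y)$, the $1$-jet of $\Phi$ differs from that of the identity by $O(\rho)$. The metric bound now follows from Lemma~\ref{lem:model}, since $\omega_T-\hat\eta_T$ is negligible on $U_a$.
\end{proof}

\section{A filling with positive scalar curvature}\label{sec:filling}

The Tian--Yau metric is asymptotic to $g[t^{-1/2},t^{1/2}]$. We show that, after connected sums, $Y^\circ$ carries a metric of positive scalar curvature in which the base $D$ grows faster.

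\begin{proposition}\label{prop:filling}
There are $t_1\geq a$, $\Lambda>0$, and a connected sum $X$ of $Y$ with copies of $\CP^2$ and $\CPbar^2$, formed in the interior of $Y_{t_1}$, such that $X\setminus D$ has a metric $h$ of positive scalar curvature with
\[
 h=g[t^{-1/2},\Lambda t^{2/3}]\qquad\text{on }\{t\geq t_1\}.
\]
\end{proposition}

We use two standard facts from \cite{GromovLawson}.
\begin{enumerate}[label=\textup{(G\arabic*)},leftmargin=3.4em]
\item\label{G:surgery}
Positive scalar curvature is preserved by surgeries of codimension at least three, including connected sums, with the metric changed only near the surgery sphere. In dimension at least three, one can likewise remove a small ball and make the metric a round cylinder near the new boundary. The latter construction is equivariant for a finite group of isometries; see also \cite{BerardBergery}.
\item\label{G:isotopy}
A smooth path of metrics of positive scalar curvature on a closed manifold gives a metric of positive scalar curvature on a cylinder which is a product near each end and has the endpoints of the path as its boundary metrics.
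\end{enumerate}

The group $\pi_1(Y^\circ)$ is cyclic of order three and is generated by the fiber of $N$ \cite[Chapter~4]{Dimca}. Let $c\in H^1(Y^\circ;\Z/3)$ be the class with value $1$ on this fiber.

\begin{lemma}\label{lem:W}
There are numbers $t_1\geq a$ and $\Lambda>0$ and a compact connected orientable four-manifold $W$ with $\partial W=N$ having the following properties.
\begin{enumerate}[label=\textup{(W\arabic*)},leftmargin=3.4em]
\item\label{W:class}
The class $c|_N$ extends to a class $c_W\in H^1(W;\Z/3)$.
\item\label{W:metric}
The manifold $W\cup([t_1,\infty)\times N)$ has a metric of positive scalar curvature which equals $g[t^{-1/2},\Lambda t^{2/3}]$ on $[t_1,\infty)\times N$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:solid-torus}, a solid torus bounded by $D$ has a metric of positive scalar curvature which equals
\[
 dr^2+\kappa r^{2/3}g_D,\qquad \tfrac12\leq r\leq1,
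\]
on a boundary collar. Remove three balls outside this collar using \ref{G:surgery}. We obtain a manifold $(\Sigma,g_\Sigma)$ of positive scalar curvature with three further boundary components, near which the metric is a round cylinder.

Evaluation on the three spheres identifies $H^2(\Sigma;\Z)$ with $\Z^3$. Orient the spheres so that their sum is homologous to $D$. Let $P\to\Sigma$ be the circle bundle with Euler number $3$ on each sphere. Its restriction to $D$ is isomorphic to $N$. Since the Euler class is divisible by three, the Gysin sequence gives $c_P\in H^1(P;\Z/3)$ with value $1$ on the fiber. The difference $c_P|_N-c|_N$ is then pulled back from $D$. Changing the isomorphism $P|_D\cong N$ by a gauge transformation $D\to S^1$ changes this difference by the reduction of an arbitrary class in $H^1(D;\Z)$. We may therefore choose the isomorphism so that
\[
 c_P|_N=c|_N.
\]

Choose a connection form $\theta_P$ which equals $\theta$ over the collar of $D$ and is pulled back from a connection of constant curvature over each spherical collar. By O'Neill's formula, as in \cite{BerardBergery}, the metric
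\begin{equation}\label{eq:P-metric}
 g_\Sigma+\lambda^2\theta_P^2
\end{equation}
has scalar curvature $\Sc_{g_\Sigma}-\frac12\lambda^2|d\theta_P|^2$. This is positive for small $\lambda>0$.

We next extend \eqref{eq:P-metric} to $r\geq1$. Fix a smooth positive function $\mu(r)$, equal to $1$ for $r\leq1$, such that $-r\mu'/\mu$ is nondecreasing and equals $\frac12$ for $r\geq2$. With $t=2r/\lambda$, consider
\[
 g[A,B],\qquad A=\lambda^2\mu(r),\qquad B=\kappa r^{2/3}.
\]
This agrees with \eqref{eq:P-metric} on the collar. Our choice of $\mu$ gives
\[
 -\frac{d^2}{dt^2}\log A\geq-\frac1{2t^2},\qquad
 \frac{t^2A^2}{8B^2}\leq C\lambda^2r^{-1/3},
\]
where $C$ is independent of $\lambda$. For $r\geq1$, Lemma~\ref{lem:formula} therefore yields
\[
 \frac{At^2}4\Sc_{g[A,B]}\geq-\frac12+\frac43-\frac23-C\lambda^2=\frac16-C\lambda^2.
\]
Fix $\lambda$ so small that this is also positive. For $r\geq2$, the functions $A$ and $B$ are constant multiples of $t^{-1/2}$ and $t^{2/3}$.

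It remains to close the three boundary components $P_1,P_2,P_3$ of $P$ over the spheres. Each is a lens space $L(3,1)$ with a Berger metric whose fibers, for small $\lambda$, are shorter than those of the round metric. Lengthening the fibers and then scaling gives a path of metrics of positive scalar curvature to a round metric of any given radius. By \ref{G:isotopy}, we may assume that the three collars are round cylinders of one arbitrary radius. Since the three Euler numbers agree, there are isometries between the $P_j$ which preserve the boundary orientations and the circle actions.

Let $\Z/3$ act on a second copy of $\CP^2$, with the Fubini--Study metric, by
\[
 [z_0:z_1:z_2]\longmapsto[z_0:\zeta z_1:\zeta^2z_2],\qquad \zeta=e^{2\pi\sqrt{-1}/3}.
\]
The action is free away from the three coordinate points. Remove balls about these points equivariantly, using \ref{G:surgery}, and pass to the quotient. This gives an oriented manifold $Z$ of positive scalar curvature with three round boundary components $Z_1,Z_2,Z_3$ and product collars. Each $Z_j$ is a lens space $L(3,2)$, and complex conjugation of one coordinate shows that it is isometric to $L(3,1)$. The class $c_Z\in H^1(Z;\Z/3)$ of the covering is nonzero on each $Z_j$. The cyclic permutation of the coordinates commutes with the action on $\CP^2$. It thus identifies the $Z_j$ with one another, preserving their orientations and the restrictions of $c_Z$.

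Choose an isometry $P_1\to Z_1$ and transport it to isometries $P_j\to Z_j$ by these identifications. The three gluing maps have the same effect on orientations, so $P\cup Z$ is orientable. The class $c_Z$ has the same nonzero value on the fibers of $P_1,P_2,P_3$. After a change of sign, it therefore agrees with $c_P$ on all three. The Mayer--Vietoris sequence gives a class on $P\cup Z$ which extends $c_P$.

Finally, choose $t_1\geq\max\{a,4/\lambda\}$, and let $W$ be the union of $P\cup Z$ with the part $t\leq t_1$ of the end. This proves \ref{W:class}. Multiplying the whole metric by a constant gives \ref{W:metric}.
\end{proof}

To identify $W$, we use the following case of Kreck's stable classification \cite[Theorem~2]{Kreck}, for the normal $1$-type $BSO\times B\Gamma$. Let $W_0$ and $W_1$ be compact connected oriented four-manifolds with the same boundary and with non-spin universal covers. Suppose that they have maps to $B\Gamma$ which induce isomorphis'ms of fundamental groups and agree on the boundary. If $W_0\cup(-W_1)$ represents zero in $\Omega_4^{SO}(B\Gamma)$, then the identity of the boundary extends to a diffeomorphism
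\[
 W_0\#j_0(S^2\times S^2)\cong W_1\#j_1(S^2\times S^2)
\]
for some $j_0,j_1\geq0$.

\begin{proof}[Proof of Proposition~\ref{prop:filling}]
Take $W$ from Lemma~\ref{lem:W}, and orient it so that $\partial W=\partial Y_{t_1}$. The homomorphism $c_W:\pi_1(W)\to\Z/3$ is onto, and its kernel is finitely generated. Surgery on disjoint interior circles representing generators makes $c_W$ an isomorphism. These surgeries have codimension three and preserve \ref{W:class} and \ref{W:metric}.

Add a copy of $\CP^2$ to both $W$ and $Y_{t_1}$, so that their universal covers are not spin. By \ref{W:class}, their classifying maps to $B(\Z/3)$ can be chosen to agree on $N$. The signature gives an isomorphism $\Omega_4^{SO}(B(\Z/3))\cong\Z$, because $H_4(\Z/3;\Z)=0$. After adding further copies of $\CP^2$ or $\CPbar^2$ to $W$, we may therefore apply Kreck's theorem.

The modified $W$, summed with copies of $S^2\times S^2$, is thus diffeomorphic relative to $N$ to a sum of $Y_{t_1}\#\CP^2$ with copies of $S^2\times S^2$. Since
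\[
 \CP^2\#(S^2\times S^2)\cong\CP^2\#\CP^2\#\CPbar^2,
\]
the latter is a sum of $Y_{t_1}$ with copies of $\CP^2$ and $\CPbar^2$. All summands added to $W$ have positive scalar curvature, so \ref{W:metric} persists by \ref{G:surgery}. By uniqueness of collars, the diffeomorphism may be taken to extend smoothly by the identity on $[t_1,\infty)\times N$. Transporting the metric gives $h$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

Let $X$, $h$, $\Lambda$, and $t_1$ be given by Proposition~\ref{prop:filling}. Fix a smooth map $f:X\to Y$ of degree one which collapses the added summands into $Y_{t_1}$ and is the identity on $U_{t_1}$. We choose the remaining constants in the order $t_2$, $M$, $t_3$, $T$.

Choose $t_2\geq t_1$ so large that, for every real number $w\geq t_2-1$,
\begin{equation}\label{eq:t2}
 \begin{gathered}
 w\geq20,\qquad Cw^{-1}\leq\tfrac12,\qquad \Lambda w^{1/6}\geq2,\\
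 e^{w^{-2}}\Bigl(1+\frac1{2w}+\frac1{w^2}\Bigr)<1+\frac5{6w}-\frac2{w^3},
 \end{gathered}
\end{equation}
where $C$ is the constant of Theorem~\ref{thm:kahler}. By compactness, there is $M\geq2$ such that
\begin{equation}\label{eq:M}
 f^*g_\infty<Mh\qquad\text{on }X\setminus\operatorname{int}U_{t_2+1}.
\end{equation}

For small $\delta>0$, put
\[
 \sigma(w)=\chi_\delta(w)\log M+(1-\chi_\delta(w))w^{-2},\qquad
 \chi_\delta(w)=\chi\Bigl(\delta\log\frac w{t_2+1}-1\Bigr).
\]
Then $\sigma''=6(1-\chi_\delta)w^{-4}+O(\delta w^{-2})$, with a constant depending on $M$. For a sufficiently small $\delta$ and some $t_3>t_2+1$, we therefore have on $[t_2-1,\infty)$
\begin{equation}\label{eq:sigma}
 \begin{gathered}
 w^{-2}\leq\sigma\leq\log M,\qquad |\sigma''|\leq\frac1{24w^2},\\
 \sigma=\log M\quad\text{for }w\leq t_2+1,\qquad
 \sigma=w^{-2}\quad\text{for }w\geq t_3.
 \end{gathered}
\end{equation}

For $T\geq t_3+1$, define on $U_{t_2}$
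\[
 G_T=g\bigl[e^{\sigma(w)}qw^{-1/2},\,M\Lambda w^{2/3}\bigr].
\]
By \eqref{eq:wq}, $w\geq t_2-1$ on this set. For finite $T$, the metric $G_T$ is smooth across $D$, since it is obtained from the metric in Lemma~\ref{lem:model}\ref{M:Ricci} by multiplying the vertical and horizontal parts by smooth positive functions. We also define $G_\infty$ on $U_{t_2}\setminus D$ by the same formula.

\begin{lemma}\label{lem:comparison}
The metrics $G_T$ have the following properties.
\begin{enumerate}[label=\textup{(C\arabic*)},leftmargin=3.4em]
\item\label{C:match}
$G_\infty=Mh$ on $\{t_2\leq t\leq t_2+1\}$.
\item\label{C:limit}
$G_\infty>g_\infty$ and $\Sc_{G_\infty}>0$ on $U_{t_2}\setminus D$.
\item\label{C:cap}
For all sufficiently large finite $T$, we have $G_T>g_T$ and $\Sc_{G_T}>\Sc_{g_T}$ on $U_{t_3+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assertion \ref{C:match} follows from \eqref{eq:sigma}. By \eqref{eq:t2}, \eqref{eq:sigma}, and Theorem~\ref{thm:kahler}\ref{K:end},
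\[
 G_T\geq(1+w^{-2})\,g[qw^{-1/2},w^{1/2}],\qquad
 g_T\leq(1+\tfrac12w^{-2})\,g[qw^{-1/2},w^{1/2}].
\]
These inequalities also hold for $T=\infty$, by passing to the limit. This proves both comparisons of metrics.

For a function $\varphi(w)$, equation \eqref{eq:wq} gives
\[
 \frac{d^2}{dt^2}\varphi(w)=q^2\varphi''(w)-q(1-q)\varphi'(w),\qquad
 \frac{d^2}{dt^2}\log q=-q(1-q).
\]
Write $G_T=g[A,B]$. Up to an additive constant,
\[
 \log A+2\log B=\log q+\sigma(w)+\tfrac56\log w,
\]
and $\frac d{dt}\log B=2q/(3w)$. Lemma~\ref{lem:formula} therefore gives
\begin{equation}\label{eq:Scal-G}
 \frac{e^\sigma\Sc_{G_T}}{4\sqrt w}
 =(1-q)\Bigl(1+\frac5{6w}+\sigma'\Bigr)
 +q\Bigl(\frac1{6w^2}-\sigma''-\frac{e^{2\sigma}}{8M^2\Lambda^2w^{7/3}}\Bigr).
\end{equation}
For finite $T$, this identity extends to $D$ by continuity. The last parenthesis is at least
\[
 \Bigl(\frac16-\frac1{24}-\frac1{32}\Bigr)\frac1{w^2}>0,
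\]
by \eqref{eq:t2} and \eqref{eq:sigma}. Setting $q=1$ proves \ref{C:limit}.

On $U_{t_3+1}$ we have $w\geq t_3$, so $\sigma=w^{-2}$. Also $q<1$ when $T$ is finite. Hence \eqref{eq:Scal-G}, \eqref{eq:t2}, and Theorem~\ref{thm:kahler}\ref{K:end} yield
\[
 \begin{aligned}
 \Sc_{G_T}
 &\geq4(1-q)\sqrt w\,e^{-w^{-2}}\Bigl(1+\frac5{6w}-\frac2{w^3}\Bigr)\\
 &>4(1-q)\sqrt w\,\Bigl(1+\frac1{2w}+\frac1{w^2}\Bigr)
 \geq\Sc_{g_T}.
 \end{aligned}
\]
This proves \ref{C:cap}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Define a smooth metric $h_T$ on $X$ by $h_T=Mh$ outside $U_{t_2}$ and
\[
 h_T=\chi(t-t_2-1)\,Mh+\bigl(1-\chi(t-t_2-1)\bigr)G_T
 \qquad\text{on }U_{t_2}.
\]
It equals $G_T$ on $U_{t_2+1}$. Consider the compact set
\[
 K=X\setminus\operatorname{int}U_{t_3+1},
\]
which is independent of $T$. By \ref{C:match}, as $T\to\infty$ the metrics $h_T$ converge smoothly on $K$ to a metric $h_\infty$ which equals $Mh$ outside $U_{t_2+1}$ and $G_\infty$ on $K\cap U_{t_2}$. Proposition~\ref{prop:filling}, \eqref{eq:M}, and \ref{C:limit} show that
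\[
 f^*g_\infty<h_\infty,\qquad \Sc_{h_\infty}>0=\Sc_{g_\infty}\circ f
 \qquad\text{on }K.
\]
The set $f(K)$ is compact in $Y^\circ$. By Theorem~\ref{thm:kahler}\ref{K:limit}, the inequalities
\[
 f^*g_T<h_T,\qquad \Sc_{h_T}>\Sc_{g_T}\circ f
\]
therefore hold on $K$ for all sufficiently large $T$. They hold on $U_{t_3+1}$ by \ref{C:cap}. The metric $g=g_T$ has positive Ricci curvature by Theorem~\ref{thm:kahler}\ref{K:Ricci}, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fibers}]
Give $X\times\mathbb T^m$ the product of the metric of Theorem~\ref{thm:main} with a flat metric. The composition of the projection to $X$ with $f$ satisfies \eqref{eq:decreasing}. Let $F$ be a regular fiber of a homotopic smooth map. Then $F$ is a closed oriented $m$-manifold, Poincar\'e dual to the pullback of the generator of $H^4(\CP^2;\Z)$. Since $\deg f=1$, the projection $F\to\mathbb T^m$ has degree one. Hence $F$ is nonempty and has a component which maps to $\mathbb T^m$ with nonzero degree. Such a manifold admits no metric of positive scalar curvature. This is clear for $m\leq1$, follows from the Gauss--Bonnet theorem for $m=2$, and is the theorem of Schoen--Yau for $m\geq3$ \cite{SchoenYau79,SchoenYau22}.
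\end{proof}

\appendix

\section{Invariant metrics on circle bundles and solid tori}\label{app:curvature}

For a metric $dr^2+g_r$, let $\mathrm{II}$ and $H$ be the second fundamental form and mean curvature of the level sets of $r$. The Gauss and Riccati equations give
\begin{equation}\label{eq:levels}
 \Sc=\Sc_{g_r}-2\partial_rH-H^2-|\mathrm{II}|^2.
\end{equation}

\begin{lemma}\label{lem:formula}
The metric \eqref{eq:ansatz} satisfies
\[
 \frac A4\Sc_{g[A,B]}
 =-\frac{d^2}{dt^2}\bigl(\log A+2\log B\bigr)
 -\frac32\Bigl(\frac d{dt}\log B\Bigr)^2-\frac{A^2}{8B^2}.
\]
\end{lemma}

\begin{proof}
Since $g_D$ is flat and $d\theta=-\omega_D$, O'Neill's formula shows that the level sets have scalar curvature $-A/(2B^2)$. Put $\alpha=(\log A)'$ and $\beta=(\log B)'$, with derivatives taken in $t$. The unit normal is $\partial_r=2A^{-1/2}\partial_t$, and the principal curvatures are $A^{-1/2}\alpha$, $A^{-1/2}\beta$, and $A^{-1/2}\beta$. Thus \eqref{eq:levels} gives
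\[
 \begin{aligned}
 A\Sc&=-\frac{A^2}{2B^2}-4(\alpha'+2\beta')+2\alpha(\alpha+2\beta)
 -(\alpha+2\beta)^2-\alpha^2-2\beta^2\\
 &=-\frac{A^2}{2B^2}-4(\alpha'+2\beta')-6\beta^2.
 \end{aligned}
\]
Dividing by four proves the formula.
\end{proof}

\begin{lemma}\label{lem:solid-torus}
There are $\kappa>0$ and a metric of positive scalar curvature on a solid torus bounded by $D$ which equals $dr^2+\kappa r^{2/3}g_D$ on a boundary collar $[\frac12,1]\times D$.
\end{lemma}

\begin{proof}
Write $D=(\mathbb R/\ell\Z)^2$ and $g_D=dx_1^2+dx_2^2$. Rounding the corner of $\min\{2\sin r,r^{2/3}\}$ gives a smooth positive function $V$ on $(0,1]$ with $V''<0$, equal to $2\sin r$ near $0$ and to $r^{2/3}$ for $r\geq\frac12$. Choose a smooth function $\nu:[0,1]\to[0,\frac12]$ which vanishes near $0$ and equals $\frac12$ for $r\geq\frac12$. Define positive functions $f_1,f_2$ by
\[
 \frac{f_1'}{f_1}=(1-\nu)\frac{V'}V,\qquad
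 \frac{f_2'}{f_2}=\nu\frac{V'}V.
\]
Normalize $f_1$ to equal $(2\pi/\ell)\sin r$ near $0$, and normalize $f_2$ to equal $f_1$ for $r\geq\frac12$. Near $r=0$, the metric
\[
 dr^2+f_1^2\,dx_1^2+f_2^2\,dx_2^2
\]
is the product of a round spherical cap with a circle. It is therefore smooth on the solid torus, and it has the stated form on the collar. For $r>0$, we have $H=V'/V$ and $|\mathrm{II}|^2\leq H^2$, so \eqref{eq:levels} gives $\Sc\geq-2V''/V>0$. On the core circle, $\Sc=2$.
\end{proof}

\section{The estimate for spin maps}\label{app:spin}

The following proposition is proved by the method of Goette--Semmelmann \cite{GSKahler}. We include it to show that Theorem~\ref{thm:main} depends on the failure of the spin condition.

\begin{proposition}\label{prop:spin}
Let $g$ be a K\"ahler metric of positive Ricci curvature on $\CP^2$, and let $X$ be a closed oriented Riemannian four-manifold. If $f:X\to\CP^2$ is a smooth spin map of nonzero degree, then
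\[
 \Sc_X\leq\|\Lambda^2df\|\,\Sc_g\circ f
\]
at some point of $X$.
\end{proposition}

\begin{proof}
For $j=1,3$, the spin condition gives a $\mathrm{spin}^c$ structure on $X$ with determinant line bundle $f^*\mathcal O(j)$. The corresponding Dirac operator has index
\[
 \tfrac18\bigl(j^2\deg f-\operatorname{sign}X\bigr).
\]
The two indices differ by $\deg f$, so one of the operators has nonzero kernel. Give its determinant line bundle the connection with curvature $F=-\ii\frac j3f^*\Ric$, where $\Ric$ is the Ricci form of $g$. At each point of $\CP^2$, there is an orthonormal coframe in which
\[
 \Ric=\lambda_1\,e^1\wedge e^2+\lambda_2\,e^3\wedge e^4,\qquad
 \lambda_1,\lambda_2>0,\qquad \Sc_g=2(\lambda_1+\lambda_2).
\]
The pullbacks of $e^1\wedge e^2$ and $e^3\wedge e^4$ are decomposable and have norm at most $\|\Lambda^2df\|$. Hence Clifford multiplication by $F$ has norm at most $\frac12\|\Lambda^2df\|\Sc_g\circ f$. The square of the Dirac operator is
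\[
 \nabla^*\nabla+\tfrac14\Sc_X+\tfrac12c(F)
\]
by \cite[Appendix~D]{LawsonMichelsohn}. If the asserted inequality failed everywhere, this operator would be positive, a contradiction.
\end{proof}

\end{document}
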